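# O-minimality of wild harmonic bundles and of variations of pure polarized TERP structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a good wild harmonic bundle with nilpotent residues is definable in an o-minimal structure, in any dimension and across all Stokes directions. In the tame case we obtain a convergent $SL_2$-orbit theorem in several variables. It extends the definability of period maps to semisimple integral local systems with quasi-unipotent monodromy at infinity. As applications, the new supersymmetric index of a wild variation of TERP structures is definable, and its Hodge loci are algebraic.

## 1 Introduction

Let $X$ be a complex manifold, $D$ a simple normal crossing hypersurface, and $(E,\bar\partial_E,\theta,h)$ a good wild harmonic bundle on $X-D$. Mochizuki [M1, M2, M3] approximates it near $D$ by simpler objects:
$$
\text{wild}\ \Longrightarrow\ \text{tame}\ \Longrightarrow\ \text{twistor nilpotent orbit}\ \Longrightarrow\ \text{orbit of split type}.
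$$
Each step comes with a bound on the error. For variations of Hodge structure much more is known. The $SL_2$-orbit theorem [Sc, CKS] gives convergent expansions. Bakker, Klingler and Tsimerman [BKT] deduced that period maps are definable in $\mathbb R_{\rm an,exp}$, and obtained a new proof of the algebraicity of Hodge loci [CDK]. The introduction of [M3] asks how the reductions are related to Schmid's theory. We show that these three results extend to harmonic bundles and TERP structures.

Locally on a ramified covering, $(E,\theta)=\bigoplus_{\mathfrak a\in I}(E_{\mathfrak a},\theta_{\mathfrak a})$, where each $\theta_{\mathfrak a}-d\mathfrak a$ is tame. We say that the **residues are nilpotent** if the residues of all $\theta_{\mathfrak a}-d\mathfrak a$ have only the eigenvalue $0$. This holds for every good wild variation of pure polarized TERP structures [M3, §7.2]. It also holds for the harmonic metric attached in [M2] to a semisimple algebraic flat connection, if the eigenvalues of the formal local monodromies have absolute value one.

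Let $\mathcal R$ be the Pfaffian closure of the structure $\mathbb R_{\mathcal G}$ of multisummable series (Subsection 2.1). It is o-minimal. "Definable" refers to $\mathcal R$ unless stated otherwise.

**Theorem 1.1.** *Assume that the residues are nilpotent. Near any point of $X$, the set $X-D$ is covered by finitely many simply connected subanalytic open sets on which the following matrices are definable:*

- *the Gram matrix of $h$ in a flat frame for $\partial_E+\bar\partial_E+\theta+\theta^\dagger$;*
- *the matrix expressing this flat frame in a meromorphic frame of the Higgs bundle.*

*If the harmonic bundle is tame, they are definable in $\mathbb R_{\rm an,exp}$.*

Thus the harmonic map, and the comparison between the Betti and Dolbeault descriptions, are o-minimal. The de Rham description is not. In rank one, with $\theta=d\mathfrak a$ and unitary frame $e$, the flat section $e^{-2\operatorname{Re}\mathfrak a}e$ is definable, while the meromorphic frame $e^{\mathfrak a-\bar{\mathfrak a}}e$ of the flat bundle oscillates. We do not know whether the hypothesis on the residues can be removed.

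The other results are as follows.

- In the tame case, the suitably rescaled metric is a real analytic function of finitely many explicit variables. Its leading term is an $SL_2^\ell$-orbit (Theorem 3.2).
- For a semisimple integral local system with quasi-unipotent monodromy at infinity, the harmonic map to the arithmetic quotient is definable (Corollary 3.4).
- The new supersymmetric index of a good wild variation of pure polarized TERP structures is definable (Theorem 6.1). This includes the nilpotent orbits of Hertling and Sevenheck [HS].
- If such a variation on an algebraic variety has an integral structure, the locus of Hodge classes of bounded norm is algebraic (Theorem 6.2).

To our knowledge, Theorem 1.1 was previously known only for variations of Hodge structure. An $SL_2$-orbit theorem for harmonic bundles on a punctured disc was proposed by Daniel (see [Da, §0.3]). The corresponding analysis of Nahm's equations is due to Schmid and Kronheimer [Sc, Kr]. Riemann–Hilbert problems on rays were used for $tt^*$ geometry by Dubrovin [Du] and for Hitchin's equations in [GMN].

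The main new difficulty is that any number of these rays can collide as the point of $X$ moves. We resolve it by reducing all iterated Cauchy integrals to finitely many Pfaffian functions with summable coefficients. The first step of this reduction follows Bleistein's treatment of a saddle point near a pole [Bl].

**Outline of this paper.** Section 2 recalls o-minimal structures and norm estimates. Section 3 treats the tame case. Section 4 studies iterated integrals, independently of harmonic bundles. Section 5 proves Theorem 1.1, and Section 6 gives the applications to TERP structures.

## 2 Preliminary

### 2.1 O-minimal structures

Let $B$ be a Banach space. For $R>0$, $\pi/2<\phi<\pi$ and $p\ge0$, put
$$
S_p=\{0<|w|<R,\ |\arg w|<\phi\}\cup\{|w|<R/(p+1)\}.
$$
Let $\mathcal G(B)$ consist of the $B$-valued functions of $(w,\eta)\in\mathbb R_{\ge0}^m\times\mathbb R^{m'}$, defined near the origin, of the form $\sum_pF_p$. Here $F_p$ is holomorphic on $S_p^m\times\{|\eta_i|<R\}$, and $\sum_p \rho^p\sup\|F_p\|<\infty$, for some $R$, $\phi$ and $\rho>1$.

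This class is closed under bounded bilinear maps: give $F_pF'_q$ the index $\max(p,q)$. The Neumann series therefore shows that $(1-\sum\eta_iK_i)^{-1}\in\mathcal G(\operatorname{End}B)$ whenever $K_i\in\mathcal G(\operatorname{End}B)$. We use two theorems.

**(O1)** [DS] There is an o-minimal structure $\mathbb R_{\mathcal G}$ in which restricted analytic functions are definable, as is every element of $\mathcal G(\mathbb C)$ on a sufficiently small box.

**(O2)** [Sp] Its Pfaffian closure $\mathcal R$ is o-minimal and contains $\exp$. A smooth function on a connected definable open set is definable if its differential is.

**Lemma 2.1.** *Let $b$ be a $B$-valued holomorphic function of exponential growth on $\{|v|<\delta\}\cup\{|\arg v|<\delta\}$. Then $F(w)=w^{-1}\int_0^\infty e^{-v/w}b(v)\,dv$ belongs to $\mathcal G(B)$.*

**Proof.** This is the argument of Ramis–Sibuya and Tougeron. Rotating the path extends $F$ boundedly to a sector of opening greater than $\pi$. Cover the remaining directions by sectors on which a truncated integral $w^{-1}\int_0^{v_j}e^{-v/w}b\,dv$, with $|v_j|=\delta/2$, is bounded.

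The differences $h_j$ on the overlaps are $O(e^{-c/|w|})$. Hence, up to a function holomorphic at $0$, $F$ is a sum of Cauchy integrals of the $h_j$ along segments ending at $0$. These segments can be taken outside $\{|\arg w|\le\phi\}$ for some $\phi>\pi/2$. Cutting them at the radii $R/(p+1)$, and then decreasing $R$, gives the $F_p$. ∎

### 2.2 Log-analytic functions

Let $X=\Delta^n$ and $D=\bigcup_{j\le\ell}D_j$, where $D_j=\{z_j=0\}$. Write $z'=(z_{\ell+1},\dots,z_n)$ and
$$
z_j=r_je^{\sqrt{-1}\vartheta_j},\qquad y_j=-\log r_j,\qquad t_j=(y_{j+1}/y_j)^{1/2}\ \ (j<\ell),\qquad t_\ell=y_\ell^{-1/2}.
$$
Let $Z(C)$ be the region where all $t_j\le C$, $\vartheta$ lies in a compact box $\Theta$, and $t_\ell$ and $z'$ are small. Put $Z=Z(1)$. Up to permuting the coordinates, finitely many such $Z$ cover $X-D$ near the origin. We shrink $Z$ without mention.

Let $\xi$ be a finite list of functions, consisting of $t,\vartheta,z'$ and some of the $r_j^c$ and $r_j^cy_j^{1/2}$ with $c>0$. As $z\to0$ in $Z$, the values of $\xi$ accumulate on a compact set $\Xi$. On $\Xi$ we have $t\in[0,1]^{\ell-1}\times\{0\}$ and $\vartheta\in\Theta$, and the other entries vanish.

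A $B$-valued function on $Z$ is **log-analytic** if it equals $\tilde F\circ\xi$ for some list $\xi$ and some $\tilde F$ real analytic near $\Xi$. Scalar log-analytic functions are definable in $\mathbb R_{\rm an,exp}$.

**Lemma 2.2.** *Let $F$ be a finite sum of terms $r^ct^mf(r,\vartheta,z')$, with $c\in\mathbb R^\ell$, $m\in\mathbb Z^\ell$, and $f$ real analytic near $\{0\}\times\Theta\times\{0\}$ with values in $B$. Suppose that, for a separating family of continuous functionals $L$, each $L\circ F$ is bounded on every $Z(C)$. Then $F$ is log-analytic.*

**Proof.** Expand $F=\sum r^\gamma t^mF_{\gamma,m}(\vartheta,z')$. Here $m$ runs over a finite set, and $\gamma$ over finitely many translates of $\mathbb Z_{\ge0}^\ell$. We claim that every non-zero term satisfies
$$
\gamma\ge0,\qquad\text{and}\qquad m_j<0\ \Longrightarrow\ \gamma_i>0\text{ for some }i\le j.\tag{1}
$$
To prove this, we may assume that $F$ is scalar and fix $\vartheta,z'$.

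Along a generic ray $y=sy^0$ with $y^0\in\mathbb R^\ell_{>0}$, the series is asymptotic to a non-zero multiple of $s^\mu e^{-s\gamma\cdot y^0}$, where $\gamma$ minimizes $\gamma\cdot y^0$. So boundedness gives $\gamma\ge0$. The same observation shows that such a series determines its coefficients.

Next let $t_j\to0$ with the other $t_i$ fixed. The terms with $\gamma_i>0$ for some $i\le j$ tend to zero. The remaining terms form a Laurent polynomial in $t_j$, which must have no negative powers. This proves (1).

For $i\le j$ we have $t_j^{-1}=y_i^{1/2}\prod_{k\ge i,\,k\ne j}t_k$. Thus a monomial satisfying (1) is a monomial in a suitable list $\xi$. Split the series according to $m$, the class of $\gamma$ modulo $\mathbb Z^\ell$, and the support of $\gamma$. Each of the finitely many parts is such a monomial times an analytic function. ∎

### 2.3 Tame harmonic bundles

For $\lambda\in\mathbb C^*$ put $\nabla^\lambda=\partial_E+\bar\partial_E+\lambda^{-1}\theta+\lambda\theta^\dagger$, and let $\sigma(\lambda)=-1/\bar\lambda$. The metric $h$ pairs a $\nabla^\lambda$-flat section and a $\nabla^{\sigma(\lambda)}$-flat section to a constant. A frame is **adapted** if its Gram matrix and the inverse of that matrix are bounded.

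For a tame harmonic bundle with nilpotent residues, we use the following results of [M1, §§12–13] (see also [M3, §§6.5, 7.4.3]).

**(T1)** Each $\lambda_0\in\mathbb C$ lies in a disc $U$ such that the prolongment $\mathcal Q_0\mathcal E$ has a holomorphic frame $v$ on $U\times X$ with the following properties.

- The family $\lambda\nabla^\lambda$ is logarithmic in this frame. The eigenvalues of the residues of $\nabla^\lambda$ are constants in $[0,1)$.
- At $\lambda=0$, $v$ is a meromorphic frame of the Higgs bundle.
- For suitable $a(p)\in\mathbb R^\ell$ and $k(p)\in\mathbb Z^\ell$, the frame $v'_p=r^{a(p)}t^{k(p)}v_p$ is adapted on every $U\times Z(C)$.

**(T2)** Fix $\lambda\ne0$. The monodromy around $D_j$ has eigenvalues of absolute value one. Write its unipotent part as $e^{2\pi N_j}$. The weight filtration $W(j)$ of $\sum_{i\le j}c_iN_i$ is independent of the $c_i>0$. It is preserved by all $N_i$, and lowered by $2$ by those with $i\le j$. There are bases $u$ of flat sections which split all the $W(j)$. If $k_j(p)$ is the $W(j)$-degree of $u_p$, then $(t^{k(p)}u_p)$ is adapted on every $Z(C)$.

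**Lemma 2.3.** *Let $R_j(\lambda)$ be the residues of $\nabla^\lambda$ at the origin in the frame $v$. After shrinking $X$, there is a flat frame $vP(\lambda,z)\prod z_j^{-R_j(\lambda)}$, where $P$ is holomorphic on $(U-\{0\})\times X$ and $P^{\pm1}=O(e^{C/|\lambda|})$.*

**Proof.** Write $\lambda\nabla^\lambda v=v\sum_{j\le n}A_j\,dz_j/z_j$. The residues are non-resonant, so there is a unique formal solution with $P(\lambda,0)=1$. Its Taylor coefficients satisfy
$$
\bigl(\lambda k_j+\operatorname{ad}A_j(\lambda,0)\bigr)P_k=-\sum_{k'\ne0}A_{j,k'}P_{k-k'}.
$$
Choose $j$ with $k_j$ maximal. The operator on the left has an inverse of norm at most $C\max\bigl(1,(|\lambda||k|)^{-M}\bigr)$, for a fixed $M$. Since $\prod_{i\ge1}\max\bigl(1,(|\lambda|i)^{-M}\bigr)\le e^{M/|\lambda|}$, we get $\|P_k\|\le C_1^{|k|}e^{M/|\lambda|}$. For $P^{-1}$, use the dual connection. ∎

## 3 The tame case

In this section the harmonic bundle is tame with nilpotent residues.

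### 3.1 Log-analyticity of the metric

Choose frames $v_i$ as in (T1) on finitely many discs $U_i$ covering $\{|\lambda|\le2\}$, with $0\in U_0$. We decrease the discs slightly when needed.

**Proposition 3.1.** *There is an orthonormal frame $e$ of $E$ on $Z$ such that $v_i'=eG_i(\lambda,z)$, where $G_i^{\pm1}$ are log-analytic with values in bounded holomorphic functions on $U_i$.*

**Proof.** On $\sigma(U_i)$, use the frame whose value at $\sigma(\lambda)$ is the $h$-dual basis of $v_i'(\lambda)$. We now have adapted frames, holomorphic in $\lambda$, on a finite covering of $\mathbb P^1$. Denote them all by $v'_i$, and define $g_{ij}$ by $v'_j=v'_ig_{ij}$.

The $g_{ij}$ are bounded, and they have the form required in Lemma 2.2. Between two frames of the same kind this is clear. Between a frame and a dual frame it follows from Lemma 2.3, because the pairing of flat frames is constant in $z$ and the eigenvalues of the $R_j$ are real constants. Hence the $g_{ij}$ are log-analytic.

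Put $e_0=v_0'(0)$, and define $Y_i$ by $e_0=v'_iY_i(\lambda)$. On the Hilbert spaces of square integrable holomorphic matrix functions, consider the operator
$$
\delta:(W_i)\longmapsto\bigl((W_i-g_{ij}W_j)_{i,j},\ W_0(0)\bigr).
$$
Then $\delta Y=(0,1)$.

The operator $\delta$ is bounded below, uniformly on $Z$. Indeed, the $Y_i^{\pm1}$ are uniformly bounded, and conjugating by them reduces the claim to the case $g_{ij}=1$. In that case, glue the $W_i$ by a partition of unity. The $\bar\partial$ of the resulting function on $\mathbb P^1$ is controlled by the differences $W_i-W_j$. So the function is close to a constant, and this constant is controlled by $W_0(0)$.

By continuity, the analytic extension of $\delta$ is bounded below near $\Xi$. Therefore
$$
Y=(\delta^*\delta)^{-1}\delta^*(0,1)
$$
is log-analytic. So are the $Y_i^{-1}$, since they are bounded. The value of $Y$ at $\infty$, in the frame dual to $v'_0$, is the Gram matrix $H_0$ of $e_0$. Take $e=e_0H_0^{-1/2}$. ∎

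Together with Lemma 2.3 at $\lambda=1$, this proves Theorem 1.1 in the tame case.

### 3.2 The $SL_2$-orbit theorem

Let $u$ be a basis as in (T2), at $\lambda=1$. Let $H$ be the Gram matrix of $(t^{k(p)}u_p)$, and let $t^k$ be the diagonal matrix with entries $t^{k(p)}$. Put $Y_j=\operatorname{diag}(k_j(p))$ and $Y_0=0$. By (T2), the limit
$$
\hat N_j=\lim_{t\to0}y_j\,t^{-k}N_jt^k
$$
exists. It has degree $0$ for $Y_1,\dots,Y_{j-1}$, and degree $-2$ for $Y_j,\dots,Y_\ell$.

**Theorem 3.2.**

1. *$H$ and $H^{-1}$ are log-analytic.*
2. *$H_{pq}\prod_jt_j^{-|k_j(p)-k_j(q)|}$ is log-analytic.*
3. *Take adjoints with respect to the value of $H$ at a point of $\Xi$ with $t=0$. Then the $(\hat N_j^\dagger,\ Y_j-Y_{j-1},\ \hat N_j)$ are commuting $\mathfrak{sl}_2$-triples.*

The matrix expressing $(t^{k(p)}u_p)$ in a frame $v'(1)$ is bounded, and has the form required in Lemma 2.2. So claim 1 follows from Proposition 3.1. For the other claims we begin with one variable, where the use of highest weights is Schmid's.

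**Lemma 3.3.** *If $n=\ell=1$, then $H_{pq}=O(t^{|k(p)-k(q)|})$, and $[\hat N^\dagger,\hat N]=Y$.*

**Proof.** Both claims are invariant under changes of basis preserving $W$. So we may assume that $[Y,N]=-2N$ and that the semisimple part of the monodromy is diagonal. We also replace $u$ by $ue^{-\vartheta N}$. Then $H$ is periodic in $\vartheta$ up to unitary conjugation.

By claim 1, $H=\sum_{m\ge0}H_m(\vartheta)t^m$ up to exponentially small terms, and each $H_m$ is bounded on $\mathbb R$. For the Gram matrix $G$ of a flat frame, harmonicity reads $\partial_\vartheta(G^{-1}\partial_\vartheta G)+\partial_y(G^{-1}\partial_yG)=0$. Put $\mathsf D=y\partial_y$ and $A=Y+H^{-1}([Y/2,H]+\mathsf DH)$. The equation becomes
$$
y^2\partial_\vartheta(H^{-1}\partial_\vartheta H)+y\,(\text{terms linear in }\partial_\vartheta H)+\mathsf DA-A-[Y/2,A]+[H^{-1}N^*H,N]=0.\tag{2}
$$

First, the $H_m$ are constant. Otherwise let $m$ be the least index of a non-constant one, and take the coefficient of $t^{m-4}$ in (2). If $m=0$, then $H_0$ is a bounded geodesic. If $m>0$, then $H_m''$ is constant and $H_m$ is bounded. Both cases are contradictions.

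The constant term of (2) now gives
$$
A_0+\tfrac12[Y,A_0]=[N^\dagger,N],\qquad A_0=\tfrac12(Y+Y^\dagger).
$$
Write $Y=Y'+\mathsf n$, where $Y'$ is the self-adjoint grading splitting $W$, so that $\mathsf n$ lowers $W$. Taking the trace against $A_0$ gives
$$
|Y'|^2+\tfrac12|\mathsf n|^2=2|N|^2 .
$$
Taking the trace against $Y'$ gives
$$
|Y'|^2-\tfrac14\sum_i i\,|\mathsf n_i|^2=\sum_i i\,|N_{(i)}|^2\ge2|N|^2,
$$
where $\mathsf n_i$ and $N_{(i)}$ are the components of $Y'$-degree $-i$. Hence $\mathsf n=0$ and $[N^\dagger,N]=Y$. We may assume $H_0=1$.

Let $\mathfrak g_m$ be the sum of the irreducible $\mathfrak{sl}_2$-submodules of highest weight at most $m$ in the matrix algebra. Then $\mathfrak g_m\mathfrak g_{m'}\subset\mathfrak g_{m+m'}$. Suppose $H_i\in\mathfrak g_i$ for $i<m$. The coefficient of $t^m$ in (2) gives
$$
\bigl(\tfrac m2(\tfrac m2+1)-\Omega\bigr)H_m\in\mathfrak g_m,\qquad
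\Omega=\tfrac14(\operatorname{ad}Y)^2+\tfrac12\operatorname{ad}Y+\operatorname{ad}N\operatorname{ad}N^*.
$$
The Casimir operator $\Omega$ acts by $s(s+1)$ in highest weight $2s$. Thus $H_m\in\mathfrak g_m$. In particular, $(H_m)_{pq}=0$ if $|k(p)-k(q)|>m$. ∎

**Proof of claims 2 and 3.** Fix $j$ and integers $n_1\ge\dots\ge n_j>0$. Restrict to the curve $z_i=e^{\sqrt{-1}\vartheta_i}\zeta^{n_i}$ $(i\le j)$, with the other coordinates fixed. As $\zeta\to+0$, we have $t_j\to0$, while the other $t_i$ are constant. The weight filtration of the restriction is $W(j)$. So Lemma 3.3 gives $H_{pq}=O(t_j^m)$ on this curve, where $m=|k_j(p)-k_j(q)|$.

In the analytic function representing $H_{pq}$, separate the terms divisible by some $r_i^c$ or $r_i^cy_i^{1/2}$ with $i\le j$. They remain log-analytic after division by $t_j^m$. Expand the rest in $t_j$. Its coefficients of order less than $m$ vanish along all these curves, hence on $Z$ by density. So $H_{pq}/t_j^m$ is log-analytic. Repeating this for each $j$ proves claim 2.

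In particular, the $Y_j$ are self-adjoint at $t=0$. Apply Lemma 3.3 on the same curves, and then let the other $t_i$ tend to zero. This gives
$$
\sum_{i,i'\le j}[\hat N_i^\dagger,\hat N_{i'}]=Y_j .
$$
The terms with $i\ne i'$ have distinct non-zero multidegrees, so they vanish. The $\hat N_i$ commute because the $N_i$ do. Claim 3 follows. ∎

### 3.3 Arithmetic quotients

By Theorem 3.2, the Gram matrix $G$ of $u$ satisfies on $Z$
$$
|G_{pq}|\le C\min(G_{pp},G_{qq}),\qquad\prod_pG_{pp}\le C\det G.\tag{3}
$$

**Corollary 3.4.** *Let a semisimple $\mathbb Z$-local system of rank $r$ on a smooth complex algebraic variety have quasi-unipotent monodromy at infinity. Let $h$ be a real tame harmonic metric on it, pure imaginary in the sense of [M1]. Then the induced map to $GL_r(\mathbb Z)\backslash GL_r(\mathbb R)/\mathbb R_{>0}O(r)$ is definable in $\mathbb R_{\rm an,exp}$, for the definable structure of [BKT].*

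**Proof.** The residues are nilpotent. The $W(j)$ are rational, so we may take $u$ rational. Once the basis is ordered by the size of the $G_{pp}$, the inequalities (3) are the classical conditions which confine $G$ to a Siegel set. Thus the definable map $G$ sends each $Z$ into finitely many Siegel sets, as required. ∎

## 4 Iterated Cauchy integrals

### 4.1 Statement

Let $\mathbb B_p(B)$ be the Banach space of $B$-valued holomorphic functions on $\{|\operatorname{Im}x_j|<\delta,\ 1\le j\le p\}$ which are $O(\exp(K\sum\cosh\operatorname{Re}x_j))$. Here $\delta$ is small. We allow $\delta$ to decrease and $K$ to increase finitely many times. Put $f_a(x)=ae^{-x}+\bar ae^x$.

For $\mathbf a=(a_1,\dots,a_p)$ with $|a_j|$ large and $|\arg a_j|$ small, define
$$
I_{\mathbf a}(A)=\int\frac{e^{-\sum f_{a_j}(x_j)}A(x)\,dx}{\prod_{j<p}(x_j-x_{j+1})},\qquad
I^0_{\mathbf a}(A)=\int\frac{e^{-\sum f_{a_j}(x_j)}A(x)\,dx}{x_p\prod_{j<p}(x_j-x_{j+1})}.
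$$
The paths are horizontal lines close to $\mathbb R$, with $\operatorname{Im}x_1<\dots<\operatorname{Im}x_p<0$. For an interval $J\subset\{1,\dots,p\}$, put $a_J=\sum_{j\in J}a_j$.

**Proposition 4.1.** *The operators $I_{\mathbf a},I^0_{\mathbf a}:\mathbb B_p(B)\to B$ are finite sums $\sum\varepsilon_i(\mathbf a)G_i$. Here the $G_i$ are operator-valued elements of $\mathcal G$ in the variables $w=(1/|a_J|)$ and $\eta=(\arg a_J)$. The $\varepsilon_i$ are definable scalar functions which are $O(e^{-c\sum|a_j|})$ for some $c>0$.*

### 4.2 Reduction in one variable

Let $a=\rho e^{\sqrt{-1}\varphi}$ and $\chi_a(x)=\cosh\frac{x-\sqrt{-1}\varphi}2$.

**Lemma 4.2.** *Every $A\in\mathbb B_1(B)$ can be written as*
$$
A=\beta\chi_a+C'-f_a'C,\qquad\beta\in B,\quad C\in\mathbb B_1(B).
$$
*The operators $A\mapsto\beta$ and $A\mapsto C$ belong to $\mathcal G$ in the variables $(1/\rho,\varphi)$.*

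**Proof.** Translation by $\sqrt{-1}\varphi$ is an operator analytic in $\varphi$, so assume $\varphi=0$. Put $s=2\sinh(x/2)$ and $u=s^2$. Then $f_a=2\rho+\rho u$ and $ds/dx=\chi_a$. The function $u=2\cosh x-2$ maps the strip onto a convex region $\mathcal H_\delta\ni0$. This region is bounded by a branch of a hyperbola, and it is stable under adding $\{|\arg v|\le\delta\}$.

Write $A/\chi_a=g(u)+sg_1(u)$ and $C=C_1(u)+sC_0(u)$. The equation becomes
$$
2C_1'-2\rho C_1=g_1,\qquad C_0+2uC_0'-2\rho uC_0=g-\beta.
$$
It is solved by
$$
C_1(u)=-\frac12\int_0^\infty e^{-\rho v}g_1(u+v)\,dv,\qquad
\beta=\frac{2\rho}\pi\int_0^\infty e^{-\rho v}\int_0^{\pi/2}g(v\cos^2\psi)\,d\psi\,dv,
$$
$$
C_0(u)=-\frac1\pi\int_0^\infty e^{-\rho v}\int_0^1\!\int_0^{\pi/2}g'(\tau u+v\cos^2\psi+\tau v\sin^2\psi)\,d\psi\,d\tau\,dv.
$$
The formula for $C_1$ follows by integration by parts.

For $g=e^{ku}$, the other two formulas give
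$$
\beta=(1-k/\rho)^{-1/2},\qquad C_0=-\tfrac12(\rho-k)^{-1/2}\int_0^ke^{\kappa u}(\rho-\kappa)^{-1/2}d\kappa .
$$
The equation then follows by integrating $\partial_\kappa\bigl(e^{\kappa u}(\rho-\kappa)^{1/2}\bigr)$ from $0$ to $k$. For general $g$, the equation is the Laplace transform of an identity between holomorphic functions of $(u,v)$, linear in $g$. That identity holds for exponentials, hence for polynomials, hence in general by Taylor expansion and analytic continuation.

Finally, let $u\in\mathcal H_{\delta'}$ with $\delta'<\delta$, and let $v$ lie in the union of a small disc and a thin sector. By convexity, the arguments of $g$, $g'$ and $g_1$ above stay in a region $\mathcal H_{\delta''}$ with $\delta''<\delta$. So the integrands are operator-valued holomorphic functions of $v$ with exponential growth, and Lemma 2.1 applies. ∎

### 4.3 Proof of Proposition 4.1

We use induction on $p$. Put $a=\sum a_j$ and $A^\Delta(x)=A(x,\dots,x)$. Successive divided differences give bounded operators $D_j$ with
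$$
A=A^\Delta(x_p)+\sum_{j<p}(x_j-x_{j+1})D_jA.
$$
Apply Lemma 4.2 to $A^\Delta$, and put
$$
A_1=A-\beta\chi_a(x_p)-C'(x_p)+C(x_p)\sum_jf'_{a_j}(x_j).
$$
Then $A_1^\Delta=0$. The last two terms together have integral zero, because $\sum\partial_{x_j}$ annihilates the denominator of $I_{\mathbf a}$. With $M=I_{\mathbf a}(\chi_a(x_p))$, we obtain
$$
I_{\mathbf a}(A)=\beta M+\sum_{j<p}\bigl(I_{(a_1,\dots,a_j)}\otimes I_{(a_{j+1},\dots,a_p)}\bigr)(D_jA_1).\tag{4}
$$
The operator $A\mapsto A_1$ is a combination of elements of $\mathcal G$ with coefficients $1,a_j,\bar a_j$. So the sum over $j$ has the required form by induction.

A direct estimate gives $M=O(e^{-c\sum|a_j|})$. It remains to prove that $M$ is definable. Put
$$
M_1=\int e^{-f_a}\chi_a\,dx=e^{-2\rho}\sqrt{\pi/\rho}.
$$
Integrating the identity of Lemma 4.2 against $e^{-f_a}$ shows that $\beta=M_1^{-1}\int e^{-f_a}A^\Delta dx$. Now differentiate $M$ with respect to the real parameters $\operatorname{Re}a_j$ and $\operatorname{Im}a_j$:
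$$
dM=I_{\mathbf a}\Bigl(d\chi_a(x_p)-\chi_a(x_p)\sum_j df_{a_j}(x_j)\Bigr).
$$
For this amplitude, $\beta=dM_1/M_1$. By (4), the induction hypothesis and (O1), the form $dM-M\,dM_1/M_1$ is definable. Hence $d(M/M_1)$ is definable, and so is $M$ by (O2).

For $I^0_{\mathbf a}$, put $x_{p+1}=0$ and write $A=A(0)+\sum_{j\le p}(x_j-x_{j+1})D_jA$. This expresses $I^0_{\mathbf a}(A)$ as $A(0)M^0$, with $M^0=I^0_{\mathbf a}(1)$, plus terms already treated. Applied to $dM^0$, it shows that $dM^0+M^0\,d(a+\bar a)$ is definable. Since $a+\bar a$ is real, (O2) shows that $e^{a+\bar a}M^0$ is definable, and hence so is $M^0$. The exponential bound is again direct. ∎

## 5 The wild case

Theorem 1.1 is local, and ramified coverings are semialgebraic. So assume that the harmonic bundle on $\Delta^n-D$ is unramifiedly good, with set of irregular values $I$.

Let $(E^0,h^0)=\bigoplus_{\mathfrak a\in I}E_{\mathfrak a}$ be its full reduction [M3, §6.4]. The meromorphic Higgs bundles of $E^0$ and $E$ are naturally identified. Each $E_{\mathfrak a}$ is the tensor product of a tame harmonic bundle with nilpotent residues and the rank one bundle with Higgs field $d\mathfrak a$. Its flat sections are $e^{-\mathfrak a/\lambda-\lambda\bar{\mathfrak a}}$ times flat sections of the tame factor.

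### 5.1 Stokes factors

Fix $\vartheta^0$, and let $\Theta$ be a small box around it. For $\mathfrak a\ne\mathfrak b$, let $d(\mathfrak a,\mathfrak b)$ be the limit of $\arg(\mathfrak a-\mathfrak b)$ as $z\to0$ and $\vartheta\to\vartheta^0$.

Choose cyclically ordered directions $d_\nu$ $(\nu\in\mathbb Z/2N)$ which include all the $d(\mathfrak a,\mathfrak b)$, satisfy $d_{\nu+N}=d_\nu+\pi$, and have gaps less than $\pi/2$. Let $\Sigma_\nu$ be the closed sector $d_\nu\le\arg\lambda\le d_{\nu+1}$.

**Proposition 5.1.** *There are $\nabla^\lambda$-flat isomorphisms $\Phi_\nu(\lambda):E^0\to E$ over $Z$, holomorphic in $\lambda$ on sectors slightly larger than $\Sigma_\nu$. They split the Stokes filtrations and have the following properties.*

*(a) For each $z\in Z$, $\Phi_\nu(\lambda)$ tends to the natural identification as $\lambda\to0$.*

*(b) $h(\Phi_\nu(\lambda)u,\Phi_{\nu+N}(\sigma\lambda)v)=h^0(u,v)$.*

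*(c) Put $J_\nu=\Phi_{\nu-1}^{-1}\Phi_\nu$. Then $J_\nu-1$ has only blocks $E_{\mathfrak b}\to E_{\mathfrak a}$ with $d(\mathfrak a,\mathfrak b)=d_\nu$. Such a block commutes with the monodromy around $D_i$ if $\mathfrak a-\mathfrak b$ has no pole along $D_i$.*

*(d) $\Phi_\nu$ commutes with the monodromy around $D_i$ if no difference of elements of $I$ has a pole along $D_i$.*

**Proof.** We use induction on $|I|$, the case $|I|=1$ being trivial. After a twist, assume $0\in I$. Let $m\in\mathbb Z_{<0}^k\times\{0\}$ be the minimal order of the irregular values. Group the elements of $I$ into classes, putting $\mathfrak a$ and $\mathfrak b$ together unless $\mathfrak a-\mathfrak b$ has order $m$. We recall the following from [M3, §§5.1.2, 6.3, 6.4].

- For $\lambda\ne0$ and each direction there is a flat Stokes filtration indexed by the classes, with $\mathfrak a<\mathfrak b$ when $\operatorname{Re}((\mathfrak a-\mathfrak b)/\lambda)>0$. It is holomorphic in $\lambda$ and compatible with the pairing.
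- Its graded object $\operatorname{Gr}$ is a sum of unramifiedly good wild harmonic bundles, one for each class. In holomorphic frames of the lattices, the connection form of $\lambda\nabla^\lambda$ on the class of $\mathfrak a$ is $d\mathfrak a$ plus $z_{i_0}z^m$ times a logarithmic form, for some $i_0\le k$.
- On a small multi-sector in $(\lambda,z_1,\dots,z_k)$, with vertex at $\lambda=0$, there is a splitting $\Psi:\operatorname{Gr}\to E$ which is flat along $z_1,\dots,z_k$. It is bounded with bounded inverse in these frames, and it tends to the natural identification as $\lambda\to0$.

It suffices to construct maps $\Phi_\nu:\operatorname{Gr}\to E$ satisfying (a)–(d), with blocks indexed by classes. We then compose them with the maps $E^0\to\operatorname{Gr}$ given by induction. The latter commute with the monodromy around $D_i$ for $i>k$, so (c) is preserved.

*Construction.* For fixed $\lambda$, the filtration depends only on $\psi=m\cdot\vartheta-\arg\lambda$. In particular, it is invariant under the monodromy around $D_i$ for $i>k$. Let $\psi_\nu$ be the value of $\psi$ at $\vartheta^0$ and a direction interior to $\Sigma_\nu$. The orders at $\psi_\nu\pm\pi/2$ are total and opposite.

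The intersections of the two corresponding filtrations give the unique splitting valid for all $|\psi-\psi_\nu|\le\pi/2$ ([BJL]; see [M3, §8.1.1]). It does not depend on the choice of the interior direction. This defines $\Phi_\nu$, and (d) is clear.

Both $\Phi_{\nu-1}$ and $\Phi_\nu$ split the filtration for all $\psi$ at distance less than $\pi/2$ from the value given by $d_\nu$. This proves (c). Pieces of different classes pair to zero, because their pairing vanishes at one of the two ends $\psi_\nu\pm\pi/2$. This proves (b).

*Proof of (a).* Fix a small sector in $\lambda$. Rotating $z_1$, cover $[\psi_\nu-\pi/2,\psi_\nu+\pi/2]$ by consecutive small multi-sectors with splittings $\Psi_1,\dots,\Psi_s$.

Consider endomorphisms of $\operatorname{Gr}$ which are flat along $z_1,\dots,z_k$. Call one *moderate* if it is $O(e^{C/|\lambda|})$ at a fixed value of $(z_1,\dots,z_k)$, uniformly in the other coordinates. Each $\Psi_i^{-1}\Psi_{i'}$ is moderate, since for neighbouring sectors it is bounded on the overlap.

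Write $\Phi_\nu=\Psi_iu_i$. Then $\Psi_1^{-1}\Psi_s=u_1u_s^{-1}$ is a factorization into unipotent block triangular matrices of opposite types. The entries of the factors are polynomials in the entries of the product. So $u_1$ is moderate, and hence so is every $u_i$.

Choose $i$ so that the $i$-th multi-sector contains the direction under consideration. Then $u_i-1$ has only blocks with $\mathfrak a<\mathfrak b$ there. Apply Gronwall's inequality along radial paths in $z_1,\dots,z_k$. The term $d(\mathfrak a-\mathfrak b)$ contributes at most $-c|z^m|+C$ to $|\lambda|\log\|u_i-1\|$, and the other terms contribute $o(|z^m|)$. So for $z$ near the origin,
$$
u_i-1=O(e^{-c'|z^m|/|\lambda|}).
$$
This proves (a). ∎

### 5.2 The amplitudes

Let $e^0$ be the orthonormal frame of $E^0$ obtained by applying Proposition 3.1 to the tame factors. Near the ray $d_\nu$, write $\lambda=e^{\sqrt{-1}d_\nu+x}$. For a block of $J_\nu-1$, put $a=(\mathfrak a-\mathfrak b)e^{-\sqrt{-1}d_\nu}$, and let $P$ be the set of $i$ such that $\mathfrak a-\mathfrak b$ has a pole along $D_i$. After shrinking $Z$ and $\Theta$, $|a|$ is large and $|\arg a|$ is small.

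**Lemma 5.2.** *In the frame $e^0$, this block is $e^{-f_a(x)}A(x,z)\prod_{i\in P}r_i^{-1}$, where $A$ is log-analytic with values in $\mathbb B_1$.*

**Proof.** The block is $e^{-f_a}$ times a flat homomorphism $F$ between the tame factors. By (a) and (b), $J_\nu$ is bounded in $\lambda$ at a fixed point of $Z$. So at that point $F=O(e^{C(|\lambda|+1/|\lambda|)})$.

Consider $F$ over one of the discs $U_i$, in the frames $v'$. By Lemma 2.3, it has the form required in Lemma 2.2, with values in the space of holomorphic functions of $\lambda$ which are $O(e^{C'/|\lambda|})$.

Fix $\lambda$, and apply (T2) to the bundle of homomorphisms. By (c), $F$ is killed by $N_i$ for $i\notin P$. So $F\in W_0(j)$ whenever $P\cap\{1,\dots,j\}=\emptyset$. For the other $j$, we have $t_j^{-1}=O(y_i^{1/2})$ for some $i\in P$. Thus $|F|$ is bounded by a power of $\prod_{i\in P}y_i$ on every $Z(C)$.

By Lemma 2.2 and Proposition 3.1, the matrix of $F\prod_{i\in P}r_i$ in the frame $e^0$ is log-analytic over each $U_i$. For $|\lambda|\ge1/2$, use the relation $J_\nu(\lambda)=(J_{\nu+N}(\sigma\lambda)^{-1})^*$, which follows from (b).

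Finally, patch these finitely many pieces by Cauchy's formula on the boundary of a strip, with kernel $e^{K(\cosh x-\cosh x')}/(x'-x)$ for $K$ large. This is a bounded linear operation on the pieces, so it preserves log-analyticity. ∎

### 5.3 Proof of Theorem 1.1

Let $e$ be the frame of $E$ which corresponds to $e^0$ under the natural identification. By Proposition 3.1, it differs from a meromorphic frame of the Higgs bundle by a definable matrix. Define $Y_\nu$ by
$$
e=\Phi_\nu(\lambda)\,e^0\,Y_\nu(\lambda).
$$
Then $Y_{\nu-1}=J_\nu Y_\nu$. By (a) and (b), the $Y_\nu$ are bounded. They tend to $1$ at $0$, and to a common limit $Y(\infty)$ at $\infty$. The Gram matrix of $e$ is $Y(\infty)^*$.

Flat frames of $E^0$ at $\lambda=1$ are definable in terms of $e^0$, since the exponential factors $e^{-2\operatorname{Re}\mathfrak a}$ are real. The map $\Phi_\nu(1)$ takes them to flat frames of $E$. It therefore suffices to show that $Y(\infty)$ and $Y_\nu(1)$ are definable, where $1\in\Sigma_\nu$.

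By Liouville's theorem,
$$
Y(\lambda)=1-\frac1{2\pi\sqrt{-1}}\sum_\nu\int_{\arg\lambda'=d_\nu}(J_\nu-1)Y_\nu(\lambda')\,\frac\lambda{\lambda'-\lambda}\,\frac{d\lambda'}{\lambda'}.\tag{5}
$$
Let $V_\nu$ be the right side of (5) with the $\nu$-th integral omitted. It is bounded and holomorphic on a thin strip in $x$ around the ray $d_\nu$. On that strip, $Y_\nu=V_\nu+T_\nu Y_\nu$, where
$$
(T_\nu W)(x)=-\frac1{2\pi\sqrt{-1}}\int_{\operatorname{Im}x'<\operatorname{Im}x}\frac{(J_\nu-1)(x')\,W(x')}{e^{x'-x}-1}\,dx'.
$$
By (c), $J_\nu-1$ is strictly block triangular, so $T_\nu^{|I|}=0$. Hence $Y_\nu=\sum_{p<|I|}T_\nu^pV_\nu$.

Substitute this into the definition of the $V_{\nu'}$. We obtain an equation
$$
V=1+\mathcal KV
$$
in the Banach space of tuples of bounded holomorphic matrix functions on the strips. By Lemma 5.2, $\mathcal K$ is a finite sum of operators $I_{\mathbf a}$ applied to amplitudes. Each amplitude is a product of

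- $V_\nu(x_1)$;
- log-analytic elements of $\mathbb B_1$, and the corresponding factors $\prod r_i^{-1}$;
- the functions $(x_j-x_{j+1})/(e^{x_j-x_{j+1}}-1)$;
- a bounded kernel which connects different strips.

Each $a_J$ is a rotated difference of irregular values, and the factors $\prod r_i^{-1}$ are together $O(\prod|a_j|)$.

Now fix $\xi_0\in\Xi$. On the part of $Z$ where $\xi$ is close to $\xi_0$, Proposition 4.1 gives $\mathcal K=\sum\varepsilon_iK_i$. Here the $\varepsilon_i$ are definable and tend to zero. The $K_i$ belong to $\mathcal G$, in the variables $w=(1/|\mathfrak a-\mathfrak b|)$ and $\eta=(\xi-\xi_0,\arg a_J)$.

Regard the real and imaginary parts of the $\varepsilon_i$ as further variables $\eta$. By Subsection 2.1, $V=(1-\mathcal K)^{-1}1$ is an element of $\mathcal G$ evaluated at definable functions.

By (5), $Y(\infty)$ is obtained from $V$ by operators $I_{\mathbf a}$. The same holds for $Y_\nu(1)$ if $1$ does not lie on a ray, after making the strips thin enough. If $1$ lies on the ray $d_\nu$, then $Y_\nu(1)=\sum_p(T_\nu^pV_\nu)(0)$ is obtained by operators $I^0_{\mathbf a}$. In all cases, Proposition 4.1 and (O1) show that the result is definable.

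The set $\Xi$ and the torus of directions $\vartheta^0$ are compact, so finitely many such regions suffice. Away from $D$, all the data are real analytic. This proves Theorem 1.1. ∎

## 6 Application to TERP structures

Consider a good wild variation of pure polarized twistor-TERP structures of weight $0$ on $X-D$ [H], [M3, §2.1]. It is a harmonic bundle with a real structure and a flat extension of $\nabla^\lambda$ in the $\lambda$-direction, given by
$$
\nabla_\lambda=d_\lambda+(\lambda^{-1}\mathcal U-\mathcal Q-\lambda\,\mathcal U^\dagger)\,d\lambda/\lambda .
$$
The self-adjoint operator $\mathcal Q$ is the new supersymmetric index. We use the following facts from [M3, §§7.1–7.3].

- The residues are nilpotent.
- $\mathcal U$ is a meromorphic endomorphism of the Higgs bundle. For a tame variation it is bounded.
- The Stokes filtrations are $\nabla_\lambda$-flat, so the maps $\Phi_\nu$ are also $\nabla_\lambda$-flat.

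### 6.1 The new supersymmetric index

**Theorem 6.1.** *The matrices of $\mathcal U$ and $\mathcal Q$ in the frames of Theorem 1.1 are definable.*

**Proof.** By Theorem 1.1, the matrices of $h$, $\theta$ and $\mathcal U$ are definable. The flatness equations are
$$
\partial_E\mathcal Q=-[\theta,\mathcal U^\dagger],\qquad[\theta,\mathcal Q]=\partial_E\mathcal U+\theta .
$$
Together with their adjoints, they express $\nabla^1\mathcal Q$ in terms of $h$, $\theta$ and $\mathcal U$. So the matrix of $\mathcal Q$ in a flat frame has a definable differential, and (O2) applies. ∎

In particular, every eigenvalue of $\mathcal Q$ is eventually monotone along any definable path approaching $D$.

### 6.2 Hodge loci

Assume that $X$ is projective. Following [KKP], an **integral structure** is a flat lattice $L$ in the real local system on $\mathbb C^*\times(X-D)$, subject to two conditions.

- The pairing of $L_{\lambda=1}$ with $L_{\lambda=-1}$ takes integer values.
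- The Stokes filtrations at $\lambda=0$ are rational. That is, for each point of $X-D$, each ray and each $c$, the flat sections with $\limsup_{\lambda\to0}|\lambda|\log|s|\le c$ form a rational subspace.

A **Hodge class** at $x$ is an element $\gamma\in L_{(1,x)}$ with $\mathcal U\gamma=\mathcal U^\dagger\gamma=\mathcal Q\gamma=0$. Equivalently, its flat continuation in $\lambda$ is a holomorphic section over $\mathbb P^1$.

**Theorem 6.2.** *For any $K$, the Hodge classes with $h(\gamma,\gamma)\le K$ form a closed algebraic subvariety of the total space of the Higgs bundle, finite over $X-D$.*

**Proof.** Locally on $X-D$, only finitely many flat sections $\gamma$ of $L$ can occur. Each of them is single-valued in $\lambda$ and real. It is a Hodge class exactly where its negative Laurent coefficients at $\lambda=0$ vanish, and its value in the Higgs bundle is then the constant coefficient. So the locus is closed analytic, and finite over $X-D$.

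By the definable Chow theorem [PS], it suffices to show that the locus is definable. By Theorems 1.1 and 6.1, this follows once we show that only finitely many flat $\gamma$ occur over each region $Z$ of Section 5.

*Reduction to the tame case.* Choose a generic direction inside each $\Sigma_\nu$, symmetrically under $\lambda\mapsto-\lambda$. Along these rays, non-zero flat sections of $E_{\mathfrak a}$ have size $\exp(-\operatorname{Re}(\mathfrak a/\lambda)+O(1/|\lambda|))$ as $\lambda\to0$. The implied constant is uniform on $Z$, because $\mathcal U$ is bounded on the tame factors.

So the Stokes filtrations along $D$ are given by growth as $\lambda\to0$, and they are rational in generic directions. In the other directions their steps are intersections of generic ones, so they are rational too. Hence the local system of $E_0$ has a rational structure. (We put $E_0=0$ if $0\notin I$.) Its fibres at $\lambda=\pm1$ contain lattices $\Lambda_\pm$, induced by $L$, which pair integrally.

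Let $\gamma$ be a Hodge class at a point of $Z$. The section $\Phi_\nu^{-1}\gamma$ is bounded. So its component in $E_{\mathfrak a}$ vanishes if $\operatorname{Re}(\mathfrak a/\lambda)<0$ somewhere in $\Sigma_\nu$. By (c), the components in $E_0$ then agree across all the rays. They form a bounded, hence constant, section $\gamma_0$, whose values at $\pm1$ lie in $\Lambda_\pm$. By (b), $h^0(\gamma_0,\gamma_0)=h(\gamma,\gamma)$.

Moreover, $\gamma_0$ determines $\gamma$. Indeed, suppose that two Hodge classes, possibly at different points of $Z$, give the same flat section $\gamma_0$. Their difference is single-valued and of exponential type in $\lambda$ and $1/\lambda$. It decays at both ends of each chosen ray. By the Phragmén–Lindelöf principle, it is zero.

*Finiteness of the $\gamma_0$.* Take a rational basis $u$ as in (T2) for $E_0$. Its Gram matrix $G$ satisfies (3), so it is comparable with its diagonal part $\operatorname{diag}(g_p)$. The coordinates of $\gamma_0$ have bounded denominators. So do those of $G\gamma_0$, because the functional $h^0(\cdot,\gamma_0)$ is the pairing with an element of $\Lambda_-$. Also,
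$$
\sum_p g_p|\gamma_{0,p}|^2\le CK,\qquad\sum_p g_p^{-1}|(G\gamma_0)_p|^2\le CK.
$$
Hence there is $c>0$ such that $(G\gamma_0)_p=0$ for all $p$ in the set $S=\{p\mid g_p<c\}$. The coordinates $\gamma_{0,p}$ with $p\notin S$ are bounded.

For $p\in S$, divide the equation $(G\gamma_0)_p=0$ by $g_p$. By (3), the resulting linear system for the remaining coordinates has bounded coefficients, and its determinant is bounded below. So all the coordinates of $\gamma_0$ are bounded, and only finitely many $\gamma_0$ occur. ∎
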